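# On piecewise hyperbolic and piecewise Euclidean complexes of non-positive curvature

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that every piecewise hyperbolic complex of curvature at most $-1$ with finitely many shapes carries a piecewise Euclidean metric of non-positive curvature. The new metric is invariant under all symmetries of the complex and is arbitrarily close to the old one in the bi-Lipschitz sense. In 1997 Charney, Davis and Moussong constructed non-positively curved piecewise Euclidean metrics on smooth hyperbolic manifolds. We also show that the converse fails, even if the space and its dimension may be changed: there is a word-hyperbolic group which acts geometrically on a piecewise Euclidean CAT(0) complex, but on no piecewise hyperbolic CAT($-1$) complex. For this we prove that no cocompact lattice in $PU(n,1)$, $n\ge2$, has an action of the second kind.

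## 1 Introduction

If simplices of hyperbolic space are glued by isometries of their faces, the result is a *piecewise hyperbolic* complex. Euclidean simplices give a *piecewise Euclidean* complex. In both cases the link of a simplex is piecewise spherical, and the complex satisfies the *link condition* if all links are CAT(1). This condition says that the complex is locally CAT($-1$) in the first case and locally CAT(0) in the second [4, II.5]. Call a group a *PH group* if it acts geometrically on a piecewise hyperbolic CAT($-1$) complex, and a *PE group* if it acts geometrically on a piecewise Euclidean CAT(0) complex. PH groups are word-hyperbolic. They arise, for example, from strict hyperbolization [8] and from small cancellation [5].

The comparison of the polyhedral, Riemannian and coarse notions of negative curvature goes back to Gromov [16, 7.A]; see also [13, 21]. It is now known that a word-hyperbolic group need not act geometrically on any CAT(0) space [23]. This does not compare the two polyhedral classes with each other. Is every PH group a PE group? Is every word-hyperbolic PE group a PH group? To our knowledge both questions have remained open.

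The first question is easy in dimension two, since replacing a hyperbolic triangle by the Euclidean triangle with the same sides increases its angles. In higher dimensions such a replacement deforms the links, and the CAT(1) condition is hard to follow through a deformation. Charney, Davis and Moussong [9] treated smooth hyperbolic manifolds by means of convex hulls in Minkowski space. As noted in [14], their construction also covers the branched covers of Gromov and Thurston. In Section 3 we answer the first question affirmatively for arbitrary complexes, without changing the underlying space (Theorem 3.1).

On the second question, Brady and Crisp [2] found a hyperbolic group of CAT(0) dimension 2 and CAT($-1$) dimension 3. Thus one may have to raise the dimension. In Section 6 we show that sometimes no dimension suffices (Theorem 6.2 and Corollary 6.3). The group is a cocompact lattice in $PU(2,1)$ for which Panov [24] constructed a piecewise Euclidean CAT(0) metric.

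Our obstruction extends a theorem of Sampson [26], based on the formula of Siu [27], that a harmonic map from a compact Kähler manifold to a real hyperbolic manifold has rank at most two (see also [6]). Gromov and Schoen [17] carried formulas of this kind over to Euclidean buildings. Later work treats hyperbolic buildings [12], DM-complexes [11], and Euclidean buildings that are not locally finite [3]. In these targets any two adjacent cells lie in a smooth totally geodesic submanifold. A hyperbolic plane with one cone point of angle greater than $2\pi$ already lacks this property, and we assume nothing of the sort.

Both proofs use the cone over a hyperbolic complex, which is assembled from pieces of Minkowski space. Near the cone over a simplex it is the orthogonal product of a Minkowski space and a Euclidean cone. In Section 3 we replace the hyperboloid by a convex polyhedral surface that respects all these products. The old links are then left undeformed, and the new ones are polar duals of hyperbolic polytopes. In Section 4 the same products split a harmonic map into a regular part and a part with values in a Euclidean cone. We read Siu's formula as the statement that a signed area, swept by the first derivatives of the map, can be computed on the boundary. In Section 5 we show that no such area is lost on the singular set, although this set may be a hypersurface.

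### 1.1 Notation

All complexes are connected and have finitely many isometry types of cells. In particular they are finite-dimensional. They carry the length metric. After two barycentric subdivisions we may assume them simplicial [4, I.7]. A *symmetry* is a simplicial isometry. An action by symmetries is *geometric* if it has finite stabilizers and finitely many orbits of simplices. A simplex counts as one of its own faces.

Let $X$ be piecewise hyperbolic. We place a $k$-simplex $\sigma$ on the upper sheet of the hyperboloid $\langle x,x\rangle=-1$ in a Minkowski space $V_\sigma$ of dimension $k+1$, and denote by $C_\sigma$ the convex cone that it spans. If $\tau\subset\sigma$, then $V_\tau\subset V_\sigma$, and the form is positive definite on the orthogonal complement of $V_\tau$. We write $pr_\tau$ for the orthogonal projection onto $V_\tau$, and put
$$N(\tau,\sigma)=(1-pr_\tau)\,C_\sigma .$$
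The cones $N(\tau,\sigma)$, $\sigma\supset\tau$, glue to the Euclidean cone $N(\tau)$ over the link of $\tau$. If $X$ is locally CAT($-1$), then every $N(\tau)$ is CAT(0) [4, II.3.14 and II.5.2].

We often use the fact that the gradient of a Sobolev function vanishes almost everywhere on its zero set. Capacity always means $2$-capacity.

## 2 Spacelike polyhedra and polar duals

Let $R$ be a compact convex polytope of full dimension in the hyperboloid of a Minkowski space.

**Definition 2.1** *The polar dual of $R$ is the set of vectors $y$ with $\langle y,y\rangle=1$ and $\max_{q\in R}\langle y,q\rangle=0$.*

These vectors are the outer unit normals to the supporting hyperplanes of $R$. They form a piecewise spherical complex with one cell for each proper face of $R$. The next theorem is due to Rivin and Hodgson [25] in dimension three, and to Charney and Davis [7] in general.

**Theorem 2.2** *The polar dual of a compact convex hyperbolic polytope is CAT(1).*

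We use it in the same way as [9].

**Lemma 2.3** *Let $P$ be a finite non-empty set of future timelike vectors in a Minkowski space $V$. Then*
$$T(P)=\{y\in V\mid \max_{p\in P}\langle y,p\rangle=0\}$$
*is a union of Euclidean polyhedral cones, and its length metric is CAT(0).*

*Proof.* Each face of $T(P)$ is orthogonal to a timelike vector, so it is Euclidean. Let $L$ be the span of $P$. Then $T(P)$ is the orthogonal product of the Euclidean space $L^\perp$ and $T(P)\cap L$. The rays through the vectors of $P$ meet the hyperboloid of $L$ in finitely many points, whose convex hull $R$ has full dimension there. The set $T(P)\cap L$ is the Euclidean cone over the polar dual of $R$ (a point if $\dim L=1$). It is CAT(0) by Theorem 2.2. □

## 3 A Euclidean structure on a hyperbolic complex

**Theorem 3.1** *Let $X$ be a locally CAT($-1$) piecewise hyperbolic complex, and let $\varepsilon>0$. There are a locally CAT(0) piecewise Euclidean complex $X_0$ and a $(1+\varepsilon)$-bi-Lipschitz homeomorphism $f:X\to X_0$ which conjugates every symmetry of $X$ to a symmetry of $X_0$.*

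*Proof.* Fix $\delta>0$ with $\cosh\delta<1+\varepsilon$. We first cover the simplices by balls, working upwards in dimension, in the manner of the protecting balls of mesh generation [10]. We shall choose radii $\rho_j\in(0,\delta)$ and a finite set $Q_\tau$ in the relative interior of each simplex $\tau$. The *ball of* $q\in Q_\tau$ is the open ball of radius $\rho(q)=\rho_{\dim\tau}$ about $q$, taken in any simplex containing $\tau$. We require the following.

1) Every isometry $\tau\to\tau'$ between simplices of $X$ maps $Q_\tau$ onto $Q_{\tau'}$.

2) Each simplex $\tau$ is covered by the balls of the points of $\bigcup_{\phi\subset\tau}Q_\phi$.

3) Let $\phi$ and $\tau$ be faces of a simplex $\sigma$, with $\phi\not\subset\tau$. Then each $q\in Q_\phi$ is at distance greater than $\rho(q)$ from $\tau$ in $\sigma$.

Suppose that the choices have been made in dimensions less than $j$. For a $j$-simplex $\phi$, let $A_\phi$ be the part of $\phi$ not covered by the balls coming from its proper faces. By Condition 2 it is a compact subset of the relative interior of $\phi$. Hence, in each simplex containing $\phi$, it has positive distance from every face that does not contain $\phi$. Only finitely many such distances occur, by Condition 1 and the finiteness of shapes. Take $\rho_j$ smaller than all of them and than $\delta$. For one $\phi$ of each isometry type choose a finite set $Q_\phi\subset A_\phi$ whose $\rho_j$-balls cover $A_\phi$. Enlarge it to be invariant under the finite group of isometries of $\phi$, and transfer it to the other simplices of this type. This completes the induction.

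For a simplex $\sigma$ put
$$P_\sigma=\Big\{\frac{q}{\cosh\rho(q)}\ \Big|\ q\in Q_\phi,\ \phi\subset\sigma\Big\},\qquad h_\sigma(x)=\min_{p\in P_\sigma}\big(-\langle x,p\rangle\big),\quad x\in C_\sigma .$$
If $x\in\sigma$ and $p$ corresponds to $q$, then $-\langle x,p\rangle=\cosh d(x,q)/\cosh\rho(q)$. Let $\tau\subset\sigma$ and $x\in\tau$. Condition 2 gives $h_\tau(x)<1$, and Condition 3 gives $-\langle x,p\rangle>1$ for $p\in P_\sigma\setminus P_\tau$. By homogeneity,

$$-\langle x,p\rangle>h_\tau(x)\qquad\text{for } x\in C_\tau\setminus\{0\},\ p\in P_\sigma\setminus P_\tau. \tag{1}$$

In particular $h_\sigma=h_\tau$ on $C_\tau$.

Let $\Sigma_\sigma=\{x\in C_\sigma\mid h_\sigma(x)=1\}$. It is a union of compact faces of the convex polyhedron $\{x\in C_\sigma\mid h_\sigma(x)\ge1\}$. Each of these faces lies in a hyperplane $\langle x,p\rangle=-1$, and so is a Euclidean polytope. By (1), $\Sigma_\tau=\Sigma_\sigma\cap C_\tau$ is a subcomplex of $\Sigma_\sigma$. Gluing the $\Sigma_\sigma$ and subdividing barycentrically, we obtain a piecewise Euclidean complex $X_0$. By Condition 1 it has finitely many shapes, and the symmetries of $X$ act on it. The radial projection $f(x)=x/h_\sigma(x)$, $x\in\sigma$, is an equivariant homeomorphism from $X$ to $X_0$.

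Consider the part of $\sigma$ where the minimum in $h_\sigma$ is attained at the vector corresponding to $q$. In polar coordinates about $q$ we have $x=q\cosh t+\xi\sinh t$, where $\xi\perp q$ is a unit vector, and
$$f(x)=\cosh\rho(q)\,(q+\xi\tanh t).$$
Here $t<\rho(q)<\delta$, since $h_\sigma(x)<1$. The map stretches radial vectors by $\cosh\rho(q)/\cosh^2t$ and angular vectors by $\cosh\rho(q)/\cosh t$. Both factors lie between $1/\cosh\delta$ and $\cosh\delta$. Therefore $f$ is $(1+\varepsilon)$-bi-Lipschitz.

It remains to check the curvature at a point $x\in X_0$. Let $x$ lie in the relative interior of $C_\tau$, and let $\sigma\supset\tau$. Near $x$ the cone $C_\sigma$ coincides with $V_\tau+N(\tau,\sigma)$. By (1), near $x$ the minimum in $h_\sigma$ is attained only on $P_\tau$. Since $P_\tau\subset V_\tau$, we have $h_\sigma=h_\tau\circ pr_\tau$ there. Thus $\Sigma_\sigma$ coincides near $x$ with the orthogonal product $\Sigma_\tau\times N(\tau,\sigma)$. By the finiteness of shapes, the size of the neighborhood can be taken independent of $\sigma$. In turn, $\Sigma_\tau$ coincides near $x$ with $x+T(P)$, where $P=\{p\in P_\tau\mid\langle x,p\rangle=-1\}$.

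Hence a small ball about $x$ in $X_0$ is isometric to a ball about the apex of $T(P)\times N(\tau)$. The first factor is CAT(0) by Lemma 2.3, and the second by the hypothesis on $X$. □

If $X$ is simply connected, then $X_0$ is CAT(0) by the Cartan–Hadamard theorem.

**Corollary 3.2** *Every PH group is a PE group, and the Euclidean complex can be taken of the same dimension as the hyperbolic one.*

Theorem 3.1 applies to all strict hyperbolizations [8] of finite complexes. In particular, the negatively curved Riemannian manifolds that Ontaneda [22] obtains by smoothing them carry piecewise Euclidean metrics of non-positive curvature.

## 4 Harmonic maps

In this section and the next, $X$ is a locally finite piecewise hyperbolic CAT($-1$) complex. We denote by $(\mathbb B,g)$ the complex hyperbolic space of real dimension $m=2n\ge4$, and by $\Delta$ its Laplacian. We fix a *harmonic* map $u:\mathbb B\to X$, that is, a map which locally minimizes energy. Two results of [17] and [20, §2.4] are needed: harmonic maps are locally Lipschitz, and the squared distance between two harmonic maps is weakly subharmonic. Indices refer to local coordinates on $\mathbb B$.

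Let $\Omega_\tau$ be the preimage of the open star of $\tau$, and $Z_\tau$ the preimage of the relative interior of $\tau$. The sets $Z_\tau$ form a countable partition of $\mathbb B$. On the open set $\Omega_\tau$ define
$$w_\tau=pr_\tau\,u\in V_\tau,\qquad r_\tau=|u-w_\tau| .$$
These maps are locally Lipschitz, $\langle w_\tau,w_\tau\rangle=-1-r_\tau^2$, and $Z_\tau$ is the zero set of $r_\tau$. If $\tau\subset\sigma$, then $\Omega_\sigma\subset\Omega_\tau$ and $w_\tau=pr_\tau w_\sigma$ on $\Omega_\sigma$.

At almost every $x\in Z_\sigma$ the maps $w_\sigma$ and $r_\sigma$ are differentiable, and $dr_\sigma=0$. At such a point put
$$U=w_\sigma(x),\qquad U_i=\partial_iw_\sigma(x),\qquad \pi_{ij}=\langle U_i,U_j\rangle,\qquad e=\operatorname{tr}_g\pi .$$
Then $\langle U,U\rangle=-1$ and $\langle U,U_i\rangle=0$, so $\pi$ is positive semidefinite. For $y$ near $x$,
$$2\cosh d(u(y),u(x))-2=\langle w_\sigma(y)-U,\,w_\sigma(y)-U\rangle+r_\sigma(y)^2 .$$
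Hence $d(u(y),u(x))^2=\pi(y-x,y-x)+o(|y-x|^2)$. So $\pi$ is the pull-back of the metric of $X$, it is locally bounded, and $e$ is the energy density. The same description of the energy holds for every locally Lipschitz map.

**Lemma 4.1** *On $\Omega_\tau$ we have $\Delta w_\tau=e\,w_\tau$. In particular $w_\tau\in W^{2,2}_{loc}$.*

*Proof.* Let $a\in V_\tau$, and let $\varphi$ be a smooth function with small support in $\Omega_\tau$. Write $u(x)$ as a positive combination of the vertices of the smallest simplex containing it. Adding $t\varphi(x)a$ changes only the coefficients of the vertices of $\tau$, and these stay positive for small $t$. Thus, with $W=u+t\varphi a$ and $\nu=-\langle W,W\rangle$, the map $W/\sqrt\nu$ is a Lipschitz competitor for $u$. Its energy density is
$$\nu^{-1}\langle\nabla W,\nabla W\rangle+\nu^{-2}\,|\langle W,\nabla W\rangle|^2 .$$
Differentiating the energy at $t=0$, and using $a\in V_\tau$, we get
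$$\int \nabla\varphi\cdot\nabla\langle w_\tau,a\rangle+e\,\varphi\,\langle w_\tau,a\rangle=0 .$$
This is the weak form of the equation. Its right-hand side is locally bounded, so elliptic regularity applies. □

For almost every $x\in Z_\sigma$ we can now put
$$U_{ij}=\partial_i\partial_jw_\sigma(x),\qquad T_{ij}=U_{ij}-\pi_{ij}U .$$
The Sobolev function $\langle w_\sigma,\partial_jw_\sigma\rangle$ vanishes almost everywhere on $Z_\sigma$. Differentiating it gives $\langle U,U_{ij}\rangle=-\pi_{ij}$. Therefore $T_{ij}$ lies in the Euclidean space $U^\perp\subset V_\sigma$.

**Lemma 4.2** *We have $\pi\in W^{1,2}_{loc}(\mathbb B)$ and $|T_{ij}|\in L^2_{loc}(\mathbb B)$. Almost everywhere*

$$\partial_k\pi_{ij}=\langle U_{ik},U_j\rangle+\langle U_i,U_{jk}\rangle. \tag{2}$$

*Proof.* Let $K$ be a Killing field with flow $\gamma_t$. The maps $u\circ\gamma_t$ are harmonic, so the functions $t^{-2}d(u,u\circ\gamma_t)^2$ are subharmonic. They are locally bounded, uniformly as $t\to0$, and converge almost everywhere to $\pi(K,K)$. Hence $\mu=\Delta\,\pi(K,K)$ is a non-negative Radon measure. By Caccioppoli's inequality a bounded subharmonic function lies in $W^{1,2}_{loc}$. Near any point there is a frame of Killing fields, and polarization gives $\pi\in W^{1,2}_{loc}$. The Sobolev functions $\pi_{ij}$ and $\langle\partial_iw_\sigma,\partial_jw_\sigma\rangle$ agree almost everywhere on $Z_\sigma$, which proves (2).

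On $\Omega_\sigma$ let $Y=Kw_\sigma$. It is locally bounded and belongs to $W^{1,2}_{loc}$. Since $K$ commutes with $\Delta$, we have $\Delta Y=K(ew_\sigma)\in L^2_{loc}$. Consequently
$$\Delta\langle Y,Y\rangle=2\langle\nabla Y,\nabla Y\rangle+2\langle Y,K(ew_\sigma)\rangle\in L^1_{loc}(\Omega_\sigma).$$
The function $q=\pi(K,K)-\langle Y,Y\rangle$ is the squared length of the component of $K^iU_i$ orthogonal to $V_\sigma$. So $q\ge0$, and $q=0$ almost everywhere on $Z_\sigma$. Its Laplacian is a signed Radon measure.

Geodesic spheres in $\mathbb B$ have constant mean curvature. Hence the derivative in $\rho$ of the mean of $q$ over $\partial B(x,\rho)$ is $(\Delta q)(B(x,\rho))$ divided by the area of this sphere. It follows that for almost every $x$ the mean of $q$ over $B(x,\rho)$ is
$$q(x)+\frac{D(x)}{2m+4}\,\rho^2+o(\rho^2),$$
where $D$ is the density of the absolutely continuous part of $\Delta q$. Thus $D\ge0$ almost everywhere on $Z_\sigma$.

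On $Z_\sigma$ we also have $\langle Y,w_\sigma\rangle=0$, so $\langle Y,K(ew_\sigma)\rangle=e\,\pi(K,K)\ge0$. Therefore the density $\mu_{ac}$ of the absolutely continuous part of $\mu$ satisfies $\mu_{ac}\ge2\langle\nabla Y,\nabla Y\rangle$ almost everywhere on $Z_\sigma$. There
$$\partial_iY=K^jT_{ij}+(\partial_iK^j)\,U_j+K^j\pi_{ij}\,U .$$
So on a compact part of a chart
$$\sum_i|K^jT_{ij}|^2\le C(1+\mu_{ac}),$$
where $C$ depends on $g$, $K$ and the Lipschitz constant of $u$, but not on $\sigma$. The right-hand side is integrable. It remains to let $K$ run through a frame. □

## 5 Signed areas and removable sets

If $\alpha$ and $\alpha'$ are $W^{1,2}_{loc}$ maps to a fixed vector space with a symmetric bilinear form, then mollification shows that

$$d\big(\langle\alpha,d\alpha'\rangle-\langle\alpha',d\alpha\rangle\big)=2\langle d\alpha\wedge d\alpha'\rangle \tag{3}$$

in the sense of distributions. For scalar functions this says that the signed area covered by the map $(\alpha,\alpha')$ can be computed on the boundary. We need (3) for the vectors $U_j$, which lie in different spaces at different points.

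**Definition 5.1** *A jet field on an open set $\Omega\subset\mathbb R^m$ assigns to almost every point vectors $a_i$ and $a_{ij}=a_{ji}$ in a finite-dimensional space with a symmetric bilinear form. The space may depend on the point, and we require*
$$\langle a_i,a_j\rangle\in L^\infty_{loc}\cap W^{1,2}_{loc},\qquad \langle a_i,a_{jk}\rangle\in L^2_{loc},\qquad \langle a_{ij},a_{kl}\rangle\in L^1_{loc},$$
$$\partial_k\langle a_i,a_j\rangle=\langle a_{ik},a_j\rangle+\langle a_i,a_{jk}\rangle .$$
*The field is Euclidean if the forms are positive definite. It satisfies the area relation if $d\theta_{jl}=\Phi_{jl}$ in the sense of distributions for all $j,l$, where*
$$\theta_{jl}=\sum_k\big(\langle a_j,a_{lk}\rangle-\langle a_l,a_{jk}\rangle\big)\,dx^k,\qquad \Phi_{jl}=2\sum_{i,k}\langle a_{ji},a_{lk}\rangle\,dx^i\wedge dx^k .$$

By Lemma 4.2, $(U_i,U_{ij})$ is a jet field. The derivatives of $w_\tau$ also form a jet field, and by (3) it satisfies the area relation.

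Recall that a $W^{1,2}_{loc}$ function has Lebesgue points outside a set of capacity zero, and that its Lebesgue values form a quasi-continuous representative [15, §4.8]. If this representative of a function in $W^{1,2}(\mathbb R^m)$ vanishes outside an open set $G$, up to a set of capacity zero, then the function belongs to $W^{1,2}_0(G)$ [18, Theorem 4.5].

**Lemma 5.2** *Let $(v_i,v_{ij})$ be a Euclidean jet field on $\Omega$ which vanishes almost everywhere on a relatively closed set $Z$ and satisfies the area relation on $\Omega\setminus Z$. Let $p=(\langle v_i,v_j\rangle)$, and let $E$ be the set of points of $Z$ at which $p$ has a Lebesgue value of rank at least two. If $E$ has capacity zero, then the area relation holds on $\Omega$.*

*Proof.* The statement is local, so we may assume that $\Omega$ is a ball, $p$ is bounded, and $H=(\sum|v_{ij}|^2)^{1/2}\in L^2(\Omega)$. Let $A=p^{1/2}$, with eigenvalues $\lambda_1\ge\dots\ge\lambda_m\ge0$. We compare $\theta$ with the corresponding form for the columns of $A$.

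Fix a point and an index $k$. Let $J$ and $J_k$ be the linear maps with columns $v_j$ and $v_{jk}$. Then
$$p=J^TJ,\qquad \partial_kp=J^TJ_k+J_k^TJ,\qquad \theta(\partial_k)=J^TJ_k-J_k^TJ .$$
Choose an orthonormal eigenbasis $e_a$ of $A$ and orthonormal vectors $f_a$ with $Je_a=\lambda_af_a$, enlarging the target space if necessary. Put $c_{ab}=\langle f_a,J_ke_b\rangle$, so that $|c_{ab}|\le H$. In the basis $e_a$,

$$(\partial_kp)_{ab}=\lambda_ac_{ab}+\lambda_bc_{ba},\qquad \theta(\partial_k)_{ab}=\lambda_ac_{ab}-\lambda_bc_{ba}. \tag{4}$$

For $t>0$ the matrix $(p+t^2)^{1/2}$ is a smooth function of $p$. Its $k$-th derivative has entries
$$\frac{(\partial_kp)_{ab}}{(\lambda_a^2+t^2)^{1/2}+(\lambda_b^2+t^2)^{1/2}},$$
which are bounded by $H$ (compare [1]). Letting $t\to0$ we obtain $A\in W^{1,2}$ and $|\nabla A|\le CH$. Since $\lambda_2$ is a Lipschitz function of $A$, also $|\nabla\lambda_2|\le CH$.

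Let $\theta^A=A\,dA-dA\,A$ and $\Phi^A=2\,dA\wedge dA$. By (3), $d\theta^A=\Phi^A$ on all of $\Omega$. Put
$$\eta=\theta-\theta^A\in L^2,\qquad F=\Phi-\Phi^A\in L^1 .$$
Then $d\eta=F$ on $\Omega\setminus Z$, and $F=0$ almost everywhere on $Z$. We have to prove that $d\eta=F$ on $\Omega$.

From $A^2=p$ we get $(\lambda_a+\lambda_b)(\partial_kA)_{ab}=(\partial_kp)_{ab}$. Also $\theta^A(\partial_k)_{ab}=(\lambda_a-\lambda_b)(\partial_kA)_{ab}$. Together with (4) this gives
$$\eta(\partial_k)_{ab}=\frac{2\lambda_a\lambda_b}{\lambda_a+\lambda_b}\,(c_{ab}-c_{ba}),$$
where the right-hand side is read as zero if $\lambda_a=\lambda_b=0$. The diagonal entries vanish, and for $a\ne b$ we have $\min(\lambda_a,\lambda_b)\le\lambda_2$. Hence

$$|\eta|\le C\lambda_2H. \tag{5}$$

Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\chi_t=\chi(\lambda_2/t)$. It is a continuous function of $p$, so its Lebesgue value is zero wherever $p$ has a Lebesgue value of rank at most one. By hypothesis this happens at all points of $Z$ outside a set of capacity zero.

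Let $\psi$ be a smooth $(m-2)$-form with compact support in $\Omega$. By the last paragraph, the coefficients of $\chi_t\psi$ are bounded functions in $W_0^{1,2}(\Omega\setminus Z)$. They are therefore limits, in $W^{1,2}$ and almost everywhere, of uniformly bounded test functions on $\Omega\setminus Z$. Testing the equation $d\eta=F$ and passing to the limit, we find
$$\int\chi_t\,\eta\wedge d\psi+\int\eta\wedge d\chi_t\wedge\psi=\int\chi_t\,F\wedge\psi .$$
By (5) the second integral is bounded by a constant times $\int_{\{t\le\lambda_2\le2t\}}H^2$, which tends to zero with $t$. Again by (5), $\eta=0$ where $\lambda_2=0$. In the limit we obtain
$$d\eta=1_{\{\lambda_2>0\}}F\quad\text{on }\Omega .$$
On $\Omega\setminus Z$ we already know that $d\eta=F$, so $1_{\{\lambda_2>0\}}F=F$ almost everywhere there. On $Z$ both sides vanish almost everywhere. Thus $d\eta=F$ on $\Omega$. □

The next lemma supplies the hypothesis on capacity.

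**Lemma 5.3** *Let $\Omega$ be a coordinate domain in $\mathbb B$. Let $r\ge0$ be a locally Lipschitz function on $\Omega$ with zero set $Z$, let $p$ be a locally bounded field of positive semidefinite forms, and let $e$ be a locally bounded function. Suppose that*

$$\Delta r^2=2\operatorname{tr}_gp+2er^2,\qquad dr\otimes dr\le p\ \text{ almost everywhere}. \tag{6}$$

*Then the set $E$ of points of $Z$ at which $p$ has a Lebesgue value of rank at least two has capacity zero.*

*Proof.* Let $x\in E$, and let $Q$ be the quadratic form given by the Lebesgue value of $p$ at $x$. The functions $r(x+ty)/t$ of $y$ vanish at $0$ and are uniformly Lipschitz on compact sets. Let $r_0$ be a locally uniform limit along a sequence $t\to0$. The fields $p(x+ty)$ converge to $Q$ in $L^1_{loc}$.

The inequality in (6) gives $|\partial_\xi r_0|\le Q(\xi)^{1/2}$ for each vector $\xi$, and hence $r_0^2\le Q$. The equation in (6) gives $\Delta_0r_0^2=2\operatorname{tr}_{g(x)}Q=\Delta_0Q$, where $\Delta_0$ is the Laplacian of the constant metric $g(x)$. So $Q-r_0^2$ is a non-negative harmonic function that vanishes at $0$, and therefore vanishes identically. As this holds for every limit $r_0$,
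$$r(y)^2=Q(y-x)+o(|y-x|^2).$$
In particular, as $y\to x$ within $Z$, the directions of $y-x$ accumulate only in $\ker Q$. This subspace has dimension at most $m-2$.

It follows that there are a rational subspace $\Pi$ of dimension $m-2$ and an integer $k$ with the following property: for all $y\in Z$ with $0<|y-x|<1/k$, the angle between $y-x$ and $\Pi$ is at most $\pi/4$. Consider the points of $E$ which have this property for given $\Pi$ and $k$, and lie in a given ball of diameter less than $1/k$. They form the graph of a Lipschitz map on a bounded subset of $\Pi$. Hence $E$ is a countable union of sets of finite $(m-2)$-dimensional Hausdorff measure. Such sets have capacity zero [15, §4.7]. □

**Proposition 5.4** *The jet field $(U_i,U_{ij})$ satisfies the area relation in every coordinate domain of $\mathbb B$.*

*Proof.* We prove the relation on $\Omega_\tau$ by downward induction on $\dim\tau$. The set $\Omega_\tau\setminus Z_\tau$ is the union of the open sets $\Omega_\sigma$ with $\sigma\supsetneq\tau$, so the relation holds there by induction. For maximal $\tau$ this set is empty.

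Write $w=w_\tau$ and $r=r_\tau$, and put
$$v_i=U_i-\partial_iw,\qquad v_{ij}=U_{ij}-\partial_i\partial_jw,\qquad p_{ij}=\langle v_i,v_j\rangle .$$
Since $w=pr_\tau w_\sigma$ on $\Omega_\sigma$, the vectors $v_i$ and $v_{ij}$ are the components of $U_i$ and $U_{ij}$ orthogonal to $V_\tau$. Every inner product in the jet field of $U$ is thus the sum of the corresponding products for $w$ and for $v$. So $(v_i,v_{ij})$ is a Euclidean jet field. It vanishes almost everywhere on $Z_\tau$, and it satisfies the area relation on $\Omega_\tau\setminus Z_\tau$.

Let us verify (6). From $r^2=-1-\langle w,w\rangle$ and Lemma 4.1,
$$\Delta r^2=-2(e-\operatorname{tr}_gp)+2e(1+r^2)=2\operatorname{tr}_gp+2er^2 .$$
From $\langle U,U_i\rangle=0$,
$$r\,\partial_ir=-\langle w,\partial_iw\rangle=\langle U-w,v_i\rangle .$$
Since $|U-w|=r$, this gives $dr\otimes dr\le p$ off $Z_\tau$. On $Z_\tau$ we have $dr=0$ almost everywhere.

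By Lemmas 5.3 and 5.2, the field $(v_i,v_{ij})$ satisfies the area relation on all of $\Omega_\tau$. Adding the relation for $w$ completes the induction. □

## 6 Complex hyperbolic lattices

**Proposition 6.1** *Let $\Gamma$ be a torsion-free cocompact lattice in $PU(n,1)$, $n\ge2$, acting by isometries on a locally finite piecewise hyperbolic CAT($-1$) complex $X$. If $u:\mathbb B\to X$ is an equivariant harmonic map, then $\pi$ has rank at most two almost everywhere.*

*Proof.* By (2), $\theta_{jl}(\partial_k)=\partial_l\pi_{jk}-\partial_j\pi_{lk}$. So Proposition 5.4 says that
$$\partial_i\partial_l\pi_{jk}-\partial_i\partial_j\pi_{lk}-\partial_k\partial_l\pi_{ji}+\partial_k\partial_j\pi_{li}=2\langle U_{ij},U_{kl}\rangle-2\langle U_{jk},U_{il}\rangle$$
in the sense of distributions. From here we follow Siu and Sampson. Use holomorphic coordinates $z^a$ and extend all expressions complex-multilinearly. Take $(i,j,k,l)=(a,\bar b,c,\bar d)$, multiply by $dz^a\wedge d\bar z^b\wedge dz^c\wedge d\bar z^d$, and sum. With
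$$\beta=\sqrt{-1}\,\pi_{a\bar b}\,dz^a\wedge d\bar z^b,\qquad \Theta=\sqrt{-1}\,T_{a\bar b}\,dz^a\wedge d\bar z^b,$$
the result is

$$\sqrt{-1}\,\partial\bar\partial\beta=-\big\langle(\Theta+\beta U)\wedge(\Theta+\beta U)\big\rangle=\beta\wedge\beta-\langle\Theta\wedge\Theta\rangle. \tag{7}$$

Let $\omega$ be the Kähler form. A real $(1,1)$-form $\xi$ with eigenvalues $\xi_a$ satisfies
$$\xi\wedge\xi\wedge\omega^{n-2}=\frac{(\sum\xi_a)^2-\sum\xi_a^2}{n(n-1)}\;\omega^n .$$
The form $\beta$ is non-negative. Hence $\beta\wedge\beta\wedge\omega^{n-2}\ge0$, with equality only where $\beta$ has complex rank at most one.

The form $\Theta$ is real and takes values in the Euclidean space $U^\perp$. On a Kähler manifold $\Delta=2g^{a\bar b}\partial_a\partial_{\bar b}$, while $e=2g^{a\bar b}\pi_{a\bar b}$. So Lemma 4.1 says that $\Theta$ has trace zero. Applying the same formula to its components in an orthonormal basis, we get $\langle\Theta\wedge\Theta\rangle\wedge\omega^{n-2}\le0$. Now (7) yields
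$$\sqrt{-1}\,\partial\bar\partial\beta\wedge\omega^{n-2}\ \ge\ \beta\wedge\beta\wedge\omega^{n-2}\ \ge\ 0 .$$

The form $\beta$ is $\Gamma$-invariant, so this inequality descends to the closed manifold $\mathbb B/\Gamma$. Since $\omega$ is closed, the left-hand side has integral zero. Thus at almost every point $\beta$ vanishes on a complex hyperplane. Up to a positive factor, $\beta(\xi,I\xi)=\pi(\xi,\xi)+\pi(I\xi,I\xi)$ for a tangent vector $\xi$, where $I$ is the complex structure. So the semidefinite form $\pi$ vanishes on the same hyperplane. □

**Theorem 6.2** *A cocompact lattice in $PU(n,1)$, $n\ge2$, does not act geometrically on any piecewise hyperbolic CAT($-1$) complex.*

*Proof.* Suppose that $\Gamma$ acts geometrically on such a complex $X$. Then $X$ is locally finite. By Selberg's lemma we may pass to a subgroup of finite index and assume that $\Gamma$ is torsion-free. The compact spaces $M=\mathbb B/\Gamma$ and $X/\Gamma$ are aspherical and have the same fundamental group, so they are homotopy equivalent.

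Every continuous map from a closed Riemannian manifold to a compact space with CAT(0) universal cover is homotopic to a Lipschitz harmonic map [20, Theorem 2.7.1]; for complexes see also [17]. Let $\bar u:M\to X/\Gamma$ be a harmonic homotopy equivalence, and let $u$ be its lift.

For each $\sigma$ we have $u(Z_\sigma)=w_\sigma(Z_\sigma)$. Almost everywhere on $Z_\sigma$ the differential $dw_\sigma$ takes values in the Euclidean space $U^\perp$, so its rank equals that of $\pi$. By Proposition 6.1 this rank is at most $2<2n$. By the area formula, the compact set $S=\bar u(M)$ has zero $2n$-dimensional Hausdorff measure. Its topological dimension is then less than $2n$ [19, Chapter VII], and its Čech cohomology vanishes in degree $2n$. But the isomorphism $\bar u^*:H^{2n}(X/\Gamma;\mathbb Z)\to H^{2n}(M;\mathbb Z)=\mathbb Z$ factors through the cohomology of $S$. This is a contradiction. □

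Panov [24] constructed a piecewise Euclidean metric on a compact orbifold quotient of the complex hyperbolic plane which is locally CAT(0) in the orbifold sense. It lifts to a locally CAT(0) piecewise Euclidean metric on a finite manifold cover. The fundamental group of this cover is a cocompact lattice in $PU(2,1)$. It is word-hyperbolic because the complex hyperbolic metric has negative curvature. Together with Corollary 3.2 this answers both questions of the introduction.

**Corollary 6.3** *There is a closed piecewise Euclidean 4-manifold of non-positive curvature whose fundamental group is word-hyperbolic and is not a PH group. The PH groups form a proper subclass of the word-hyperbolic PE groups.*

The group in Corollary 6.3 acts geometrically on the complex hyperbolic plane, which is CAT($-1$) after scaling. So our results do not decide whether every word-hyperbolic PE group acts geometrically on some CAT($-1$) space when this space is not required to be polyhedral.
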